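# ANN for general norms and for the planar earth mover's distance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give approximate-near-neighbor data structures for arbitrary norms and for the earth mover's distance. Let $n$ be the number of input objects and fix $\epsilon\in(0,1]$. The first data structure handles any norm on $\mathbb R^d$ that is given by an oracle. It has approximation factor $O(\epsilon^{-2}\log d)$, space $n^{1+\epsilon}\,\mathrm{poly}(d)$, query time $n^{\epsilon}\,\mathrm{poly}(d)$ and polynomial preprocessing time. To our knowledge, this factor was previously attained only in the cell-probe model, and the best factor with efficient queries was $\exp(\tilde O(\sqrt{\log d}))$. The second data structure stores sets of $m$ points in the plane, or in any fixed dimension, under the earth mover's distance. It has the same bounds with $m$ in place of $d$, and its approximation factor is $O(\epsilon^{-3}\log\log m)$. This improves exponentially on the logarithmic factor known since 2002. Both constructions resemble a recipe that Driemel and Psarros used for time series: replace an object by a signature, and hash the signature.

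## 1 Introduction

Near-neighbor search is well understood for the Euclidean and Manhattan distances, and the usual way to handle another distance is to embed it into one of these. Two basic cases have resisted this approach. The first is a general norm on $\mathbb R^d$. Since 2018 it has been known that few memory accesses suffice for a logarithmic approximation, but not how to find the right memory cells efficiently. The second is the earth mover's distance in the plane, a standard measure for comparing images and point patterns. One may think of it as the least work needed to rearrange one pile of sand into another. Here embeddings give a logarithmic approximation, and the question is whether polynomial space allows a substantially better one.

We answer both questions. We begin by defining the problem.

**Definition 1 (Earth mover's distance).** For multisets $A=\{a_1,\dots,a_m\}$ and $B=\{b_1,\dots,b_m\}$ in $\mathbb R^k$, let
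$$\mathrm{EMD}(A,B)=\min_{\pi}\sum_{i=1}^m\|a_i-b_{\pi(i)}\|_\infty,$$
where $\pi$ ranges over all permutations.

The dimension $k$ is a constant throughout, so the choice of ground norm affects only constant factors.

**Definition 2 ($c$-ANN problem).** Given a set $\Pi$ of $n$ points in a metric space and a radius $r>0$, build a randomized data structure that treats each fixed query $q$ as follows.

- Every point it returns belongs to $\Pi$ and lies within distance $cr$ of $q$.
- If some point of $\Pi$ lies within distance $r$ of $q$, it returns a point with probability at least $2/3$.

### 1.1 Previous work

We consider data structures with polynomial space and sublinear query time, and we list the best bounds known to us.

For a general norm, John's theorem and Euclidean hashing give the factor $O(\sqrt d)$. Much better factors are known for $\ell_\infty$ [14] and for symmetric norms [6]. Andoni, Naor, Nikolov, Razenshteyn and Waingarten [4] obtained $O(\epsilon^{-2}\log d)$ for every norm in the cell-probe model, and left open whether the query algorithm can be made efficient. In [5] they obtained efficient queries with factor $\exp(\tilde O(\sqrt{\log d}))$ after exponential preprocessing, and with factor $\exp(\tilde O(\log^{2/3}d))$ after polynomial preprocessing.

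Naor's average John theorem [20] says that the square root of any $d$-dimensional norm embeds into Hilbert space with average distortion $O(\sqrt{\log d})$. Its proof uses duality and gives no efficient map. Kush, Nikolov and Tang [18] showed that efficient average-distortion embeddings lead to efficient data structures. They constructed such embeddings for particular norms and asked for a general construction.

For the earth mover's distance on a planar grid of side $\Delta$, Charikar [9] and Indyk and Thaper [15] obtained the factor $O(\log\Delta)$ by embedding into $\ell_1$. For sets of $m$ points one may take $\Delta=\mathrm{poly}(m)$. Every embedding into $\ell_1$ has distortion $\Omega(\sqrt{\log \Delta})$ [21], and sketches of constant size cannot give a constant factor [3]. Smaller factors are known at the price of space exponential in a power of $\Delta$ [1, 2]. Jayaram, Waingarten and Zhang [16] used data-dependent hashing to obtain $\tilde O(\log m)$, even when the ground space has high dimension.

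### 1.2 Known techniques

A similar scheme appears in the work of Driemel and Psarros [12] on time series under the Fréchet distance, continued in [8]. They replace a curve by its *signature* [11], snap the signature to a randomly shifted grid, and use the result as a dictionary key. Two properties make this work.

1. A signature is a simple object that stays close to the input.
2. The features retained by a signature reappear in every near neighbor.

Our constructions resemble this design, although none of the lemmas about curves applies in our setting. For norms we have an analogue of the first property, taking "simple" to mean "short in a Euclidean norm". The resulting signature is classical. It is the residual of Moreau's proximal map [19], and its cost is the Moreau envelope, a variant of the $K$-functional of interpolation theory.

For the earth mover's distance we also have an analogue of the second property. The retained features are regions in which a set is unusually expensive to transport. Their analysis is a Calderón–Zygmund decomposition with a Whitney-type partition of unity; see [22].

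We also use three standard tools. These are partition trees that remove dense balls and hash the remaining points [4, 7, 18], Gaussian projections followed by a shifted grid [10], and consistent sampling [9, 17].

### 1.3 Preliminaries

We write $[N]=\{1,\dots,N\}$ and take logarithms to base $2$. By scaling we may assume $r=1$.

The *randomly shifted grid* of width $w$ maps $y\in\mathbb R$ to $\lfloor (y+s)/w\rfloor$, where $s$ is uniform in $[0,w)$. It separates $y$ and $y'$ with probability $\min\{1,|y-y'|/w\}$.

We work on a real RAM. A norm on $\mathbb R^d$ is given by an evaluation oracle and is assumed to be within a factor $2^{\mathrm{poly}(d)}$ of the standard Euclidean norm. The ellipsoid method then finds, in polynomial time, an inner product whose norm $|\cdot|$ satisfies
$$\|z\|\le|z|\le \mathrm{poly}(d)\,\|z\|\quad\text{for all }z; \tag{1}$$
see [13, Section 4.6]. Appendix A accounts for the precision with which convex programs are solved.

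### 1.4 Our contributions

Our first result makes the cell-probe bound of [4] algorithmic. It is proved in Section 2.

**Theorem 3.** *Fix $\epsilon\in(0,1]$. For every norm on $\mathbb R^d$, $d\ge2$, the $O(\epsilon^{-2}\log d)$-ANN problem can be solved with space $n^{1+\epsilon}\mathrm{poly}(d)$, query time $n^{\epsilon}\mathrm{poly}(d)$ and preprocessing time $n^{2+\epsilon}\mathrm{poly}(d)$.*

Near points have near signatures at every level of simplification. We show that at one of $O(\log d)$ levels the signatures of the input are also spread out, so that a shifted grid separates them.

Applied to the earth mover's distance, Theorem 3 only recovers the factor $O(\log m)$. Section 3 improves this.

**Theorem 4.** *Fix $k\ge1$ and $\epsilon\in(0,1]$. For multisets of $m\ge4$ points in $\mathbb R^k$ under the earth mover's distance, the $O(\epsilon^{-3}\log\log m)$-ANN problem can be solved with space $n^{1+\epsilon}\mathrm{poly}(m)$, query time $n^{\epsilon}\mathrm{poly}(m)$ and preprocessing time $n^{2+\epsilon}\mathrm{poly}(m)$.*

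The proof rests on a dichotomy. Either many input sets have features that are rare in the input but shared by their near neighbors, or most input sets lie close to a Euclidean ball of polylogarithmic radius. In the first case we hash the features. In the second, the method of Theorem 3 loses only the logarithm of that radius.

### 1.5 Signatures

Let $V$ be a finite-dimensional real vector space with a norm $\|\cdot\|$ and an inner product. We write $|\cdot|$ for the inner-product norm and assume $\|z\|\le|z|$ for all $z$.

**Definition 5 ($\tau$-signature).** For $\tau>0$ and $z\in V$, let
$$K_\tau(z)=\min_{y\in V}\Big(\|z-y\|+\frac{|y|^2}{2\tau}\Big).$$
The unique minimizer $\sigma_\tau(z)$ is the *$\tau$-signature* of $z$.

The following facts are standard in convex analysis.

**Lemma 6.** *For all $z,z'\in V$ the following hold.*

*(i) $K_\tau$ is convex and $1$-Lipschitz for $\|\cdot\|$, and $K_\tau(z)\ge\|z\|-\tau/2$.*

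*(ii) $|\sigma_\tau(z)-\sigma_\tau(z')|^2\le2\tau\|z-z'\|$.*

*(iii) $|\sigma_\tau(z)|^2/(4\tau)\le K_{\tau/2}(z)-K_\tau(z)\le|\sigma_\tau(z)|^2/(2\tau)$.*

*Proof.* The objective is jointly convex in $(z,y)$ and $1$-Lipschitz in $z$. It is at least $\|z\|-|y|+|y|^2/(2\tau)\ge\|z\|-\tau/2$. This proves (i).

Let $y=\sigma_\tau(z)$ and $u=y/\tau$. By optimality, $u$ is a subgradient of $\|\cdot\|$ at $z-y$. That is,
$$\langle u,z-y\rangle=\|z-y\|,\qquad \langle u,v\rangle\le\|v\|\ \text{ for all }v. \tag{2}$$
Define $y',u'$ in the same way for $z'$. By (2) we have $\langle u-u',(z-y)-(z'-y')\rangle\ge0$. Hence
$$|y-y'|^2/\tau\le\langle u-u',z-z'\rangle\le2\|z-z'\|,$$
which is (ii).

The upper bound in (iii) follows by using $y$ as a candidate for $K_{\tau/2}(z)$. For the lower bound, (2) shows that every $v$ satisfies
$$\|z-v\|+\frac{|v|^2}{\tau}\ge\|z-y\|+\frac{|y|^2-\langle y,v\rangle+|v|^2}{\tau}\ge\|z-y\|+\frac{3|y|^2}{4\tau}=K_\tau(z)+\frac{|y|^2}{4\tau}.\qquad\square$$

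## 2 A logarithmic approximation for general norms

This section proves Theorem 3. The partition tree described here works in any metric space, and we use it again in Section 3.

### 2.1 Splitters

Let $P$ be a finite set, and let $h$ assign a label to every point of the space. For $p\in P$, write $P_h(p)=\{x\in P:h(x)=h(p)\}$.

**Definition 7 (Splitter).** A random map $h$ is a *$(\delta,\beta)$-splitter* for $P$ if, for every $p\in P$ and every $q$ within distance $\delta$ of $p$,
$$\mathbb E\Big[\mathbf 1_{h(p)=h(q)}\cdot\big(|P|/|P_h(p)|\big)^{\epsilon}\Big]\ge1+\beta .$$

**Lemma 8.** *Suppose that $h$ separates two independent uniform points of $P$ with probability at least $\gamma$. Suppose also that it separates any two points at distance at most $\delta$ with probability at most $\epsilon\gamma/8$. Then $h$ is a $(\delta,\epsilon\gamma/4)$-splitter.*

*Proof.* Let $t=|P_h(p)|/|P|$. If two points are separated from each other, one of them is separated from $p$. So $\mathbb E[1-t]\ge\gamma/2$. We have $t^{-\epsilon}\ge1+\epsilon(1-t)$, and the right side is at most $2$. The expectation in Definition 7 is therefore at least $1+\epsilon\gamma/2-2\cdot\epsilon\gamma/8$. $\square$

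We call $P$ *spread around* $o\in P$ if both of the following hold:

- at least $3|P|/4$ points of $P$ lie within distance $2$ of $o$;
- every point of $P$ has distance at least $1$ from at least half of the points of $P$.

### 2.2 The data structure

Fix $\delta\le\epsilon/32$ and $\beta\le\epsilon/16$. Assume for now that every spread set, in every rescaling of the metric, has a $(\delta,\beta)$-splitter.

**The data structure.** We build $\lceil2n^\epsilon\rceil$ independent trees. Each node has a set $P\subseteq\Pi$ and an integer budget. The root has the set $\Pi$ and budget $\lceil n^\epsilon/\beta\rceil$, and the budget drops by one from parent to child. A node with an empty set or budget $0$ is a leaf and stores nothing.

At any other node, find the least $R$ for which a closed ball of radius $R$, centered at some $o\in P$, contains more than half of $P$.

- If $R\le1/\delta$, the node is a *ball node*. It stores $o$ and has one child, whose set consists of the points outside the ball.
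- If $R>1/\delta$, the node is a *hash node*. We divide all distances by $R$, sample a $(\delta,\beta)$-splitter $h$ for the rescaled metric, and create one child for each nonempty label class of $P$.

To see that the splitter exists, note that the second condition for being spread holds by the minimality of $R$. If the first condition holds too, we use the assumption. Otherwise more than half of $P$ lies within rescaled distance $1$ of $o$, and more than a quarter lies beyond distance $2$. We then draw $t$ uniformly from $[1,2]$ and label each point by whether it lies within distance $t$ of $o$. Lemma 8 applies with $\gamma=1/4$.

**The query algorithm.** A query $q$ runs the following procedure from the root of each tree. If no tree reports a point, the answer is "no".

```
query(node v, point q)
  if v is a leaf: stop
  if v is a ball node with center o:
      if dist(q, o) <= 1/δ + 1: report o
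      else: query(child of v, q)
  if v is a hash node with map h:
      if v has a child with label h(q): query(that child, q)
```

### 2.3 Analysis

**Lemma 9.** *The data structure solves the $(1/\delta+1)$-ANN problem. Suppose that a point or a splitter takes space $T$, that evaluating a distance or a splitter takes time $T$, and that sampling a splitter for $P$ takes time $|P|T$. Then, up to a factor $O(\log n)$, the space is $n^{1+2\epsilon}T/\beta$, the query time is $n^{2\epsilon}T/\beta$, and the preprocessing time is $n^{2+2\epsilon}T/\beta$.*

*Proof.* Every reported point lies within distance $1/\delta+1$ of $q$. Now let $p\in\Pi$ lie within distance $1$ of $q$, and put $x_j=\max\{0,1-j\beta n^{-\epsilon}\}$. We claim that a node with set $P\ni p$ and budget $j$ reports a point with probability at least $|P|^{-\epsilon}-x_j$.

For $j=0$ the claim is trivial. At a hash node, the rescaled distance between $p$ and $q$ is at most $\delta$. By induction and Definition 7, the probability is at least
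$$\mathbb E\big[\mathbf 1_{h(p)=h(q)}\big(|P_h(p)|^{-\epsilon}-x_{j-1}\big)\big]\ge(1+\beta)|P|^{-\epsilon}-x_{j-1}\ge|P|^{-\epsilon}-x_j .$$
At a ball node, $o$ is reported if $p$ lies in the ball. Otherwise $p$ belongs to the child, which has at most $|P|/2$ points. The same estimate then applies, because $2^\epsilon\ge1+\beta$.

At the root we have $x_j=0$, so each tree succeeds with probability at least $n^{-\epsilon}$. All trees fail with probability at most $e^{-2}<1/3$.

The sets at any one depth of a tree are disjoint, and finding $R$ takes $|P|^2$ distance evaluations. A query follows one path in each tree. This gives the resource bounds. $\square$

It remains to split a spread set. The next lemma only requires most of the set to lie *close* to a Euclidean ball. We need this extra freedom in Section 3.

**Lemma 10.** *There is an absolute constant $\kappa>0$ with the following property. Let $V$ be as in Section 1.5, let $P\subset V$ be spread around $0$, and let $D\ge2$. Let $P_0\subseteq P$ contain at least $5|P|/8$ points. Suppose that every $x\in P_0$ has $\|x\|\le2$ and admits a point $\hat x$ with*
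$$\|x-\hat x\|\le1/32,\qquad|\hat x|\le D .$$
*If $\delta\le\kappa\epsilon^2/\log D$, then $P$ has a $(\delta,\Omega(\epsilon/\log D))$-splitter.*

*If moreover $|z|\le\Gamma\|z\|$ for all $z$, the splitter meets the requirements of Lemma 9 with $T=\mathrm{poly}(\dim V,\log(\Gamma D/\delta))$.*

*Proof.* Let $x,x'$ denote independent uniform points of $P_0$.

*Choosing the level.* Each point of $P_0$ has distance at least $1$ from at least $|P_0|-|P|/2\ge|P_0|/5$ points of $P_0$. Hence $\mathbb E\|x-x'\|\ge1/5$, and so $\mathbb E\|x-b\|\ge1/10$ for every $b\in V$. Define
$$F(\tau)=\min_{b\in V}\mathbb E\,K_\tau(x-b),\qquad \tau_j=2^j/32,\qquad J=\lceil\log(1024D^2)\rceil .$$
Lemma 6(i) gives $F(\tau_0)\ge1/10-1/64$. Taking $b=0$ and $y=\hat x$ gives $F(\tau_J)\le1/32+1/64$. Thus $F(\tau_0)-F(\tau_J)\ge1/32$. With $\xi=1/(128J)$, some $j\in[J]$ satisfies
$$F(\tau_{j-1})-F(\tau_j)\ge4\xi. \tag{3}$$

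For each $j\in[J]$, find a point $b_j$ that attains $F(\tau_j)$ up to an additive error $\xi$, and let
$$\mu_j=\mathbb E\big[K_{\tau_j/2}(x-b_j)-K_{\tau_j}(x-b_j)\big].$$
The index in (3) has $\mu_j\ge3\xi$. Fix any index with $\mu_j\ge2\xi$, and drop the subscript. For $z\in V$, define
$$g(z)=\sigma_\tau(z-b)/\sqrt\tau,\qquad H(z)=K_{\tau/2}(z-b)-K_\tau(z-b).$$
Then $\mathbb E H(x)=\mu$. By Lemma 6, $H$ is $2$-Lipschitz, and
$$|g(z)-g(z')|^2\le2\|z-z'\|,\qquad 2H(z)\le|g(z)|^2\le4H(z). \tag{4}$$

*The signatures are spread out.* Let $\bar y=\mathbb E\,\sigma_\tau(x-b)$. Add $\bar y$ to $b$ and subtract it from every signature. This leaves each term $\|x-b-y\|$ unchanged and lowers the mean of $|y|^2/(2\tau)$ by $|\bar y|^2/(2\tau)$. Since $b$ is optimal up to $\xi$, it follows that $|\mathbb E g(x)|^2\le2\xi\le\mu$. By (4),
$$\mathbb E|g(x)-g(x')|^2=2\,\mathbb E|g(x)|^2-2\,|\mathbb Eg(x)|^2\ge2\mu. \tag{5}$$

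At least one of the following two cases applies.

*Case 1: $\mathbb E|H(x)-H(x')|\ge\mu/32$.* Snap $H$ to a randomly shifted grid of width $8$. The values of $H$ on $P_0$ differ by at most $8$. So two uniform points of $P$ are separated with probability at least $\gamma=(5/8)^2\mu/256=\Omega(\xi)$. Points at distance at most $\delta$ are separated with probability at most $\delta/4$.

*Case 2: $\mathbb E|H(x)-H(x')|\le\mu/16$.* Jensen's inequality gives $\mathbb E|H(x)-\mu|\le\mu/16$. By (4),
$$|g(x)-g(x')|^2\le8H(x)+8H(x')\le16\mu+8|H(x)-\mu|+8|H(x')-\mu| .$$
Together with (5), this shows $\mathbb E\min\{|g(x)-g(x')|^2,16\mu\}\ge\mu$. Consequently $|g(x)-g(x')|^2\ge\mu/2\ge\xi$ with probability at least $1/32$.

Draw a standard Gaussian vector $a$, and snap $\langle a,g(\cdot)\rangle$ to a randomly shifted grid of width $w=\sqrt\xi/2$. A standard Gaussian exceeds $1$ in absolute value with probability more than $0.3$. So any pair with $|g(x)-g(x')|\ge w$ is separated with at least this probability, and two uniform points of $P$ are separated with probability $\gamma=\Omega(1)$. By (4), points at distance at most $\delta$ are separated with probability at most $\sqrt{2\delta}/w$.

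Since $\delta=O(\kappa\epsilon^2\xi)$, Lemma 8 applies in both cases once $\kappa$ is small enough. The bound on $T$ is verified in Appendix A. $\square$

**Theorem 3 (restated).** *For every norm on $\mathbb R^d$, the $O(\epsilon^{-2}\log d)$-ANN problem can be solved with space $n^{1+\epsilon}\mathrm{poly}(d)$, query time $n^{\epsilon}\mathrm{poly}(d)$ and preprocessing time $n^{2+\epsilon}\mathrm{poly}(d)$.*

*Proof.* Choose an inner product satisfying (1). At a hash node whose set is spread, replace every point $z$ by $(z-o)/R$. Apply Lemma 10 with $P_0=\{x\in P:\|x\|\le2\}$, with $\hat x=x$, and with $D,\Gamma=\mathrm{poly}(d)$. This allows $\delta=\Theta(\epsilon^2/\log d)$ and $\beta=\Theta(\epsilon/\log d)$. The theorem follows from Lemma 9, applied with $\epsilon/3$ in place of $\epsilon$. $\square$

## 3 Improving the factor to $O(\log\log m)$ for the earth mover's distance

This section proves Theorem 4. Constants may depend on $k$.

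We first work on the grid $\Omega=\{0,\dots,\Delta\}^k$ with the $\ell_\infty$ metric, where $\Delta=2^{L-1}$ and $L\ge2$. Let $V$ be the space of vectors in $\mathbb R^\Omega$ whose entries sum to zero. Write $\phi\cdot x=\sum_{z}\phi(z)x(z)$, and define
$$\|x\|=\max\{\phi\cdot x\ :\ \phi:\Omega\to\mathbb R\text{ is $1$-Lipschitz}\}.$$
By Kantorovich–Rubinstein duality, $\mathrm{EMD}(A,B)=\|\mathbf 1_A-\mathbf 1_B\|$, where $\mathbf 1_A$ is the multiplicity vector of $A$. Products of functions and vectors written without a dot are pointwise.

### 3.1 Salient cells

A *cell* of level $\ell\in\{0,\dots,L-1\}$ is a pair $Q=(\ell,v)$ with $v\in\Omega\cap2^\ell\mathbb Z^k$. Its *tent* is
$$\psi_Q(z)=\prod_{i=1}^k\max\{0,\,1-|z_i-v_i|/2^\ell\}.$$
We add a single cell $(L,0)$ whose tent is identically $1$. Let $N$ be the number of cells; note that $N\ge4$.

The tent $\psi_Q$ is $k2^{-\ell}$-Lipschitz and has support $U_Q=\{z\in\Omega:\|z-v\|_\infty<2^\ell\}$. The tents of one level sum to $1$, and each point lies in at most $2^k$ of their supports.

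Let $e_v$ be the unit vector at $v$. For $x\in\mathbb R^\Omega$, define
$$S_\ell x=\sum_v(\psi_{(\ell,v)}\cdot x)\,e_v .$$
This is a fractional way of snapping $x$ to level $\ell$. The map $S_0$ is the identity $I$, and $S_L$ vanishes on $V$. We also have $S_{\ell+1}S_\ell=S_{\ell+1}$, because multilinear interpolation at level $\ell$ reproduces each tent of level $\ell+1$.

For $Q=(\ell,v)$ with $\ell<L$, put $\omega_Q=2^{-\ell-1}(e_v-S_{\ell+1}e_v)\in V$. For the top cell, put $\omega_Q=0$. Since $S_{\ell+1}$ moves mass by less than $2^{\ell+1}$, we have $\|\omega_Q\|\le1$. Moreover, every $x\in\mathbb R^\Omega$ and $\ell<L$ satisfy
$$(S_\ell-S_{\ell+1})x=(I-S_{\ell+1})S_\ell x=\sum_{Q\text{ of level }\ell}2^{\ell+1}(\psi_Q\cdot x)\,\omega_Q. \tag{6}$$
Summing over $\ell$ shows that the vectors $\omega_Q$ span $V$.

The *local cost* of $x\in V$ in $Q$ is the seminorm
$$a_Q(x)=\max\{\phi\cdot x\ :\ \phi\text{ is $1$-Lipschitz and vanishes outside }U_Q\}.$$

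**Lemma 11.** *Let $\mathcal F$ be a family of cells such that each point of $\Omega$ lies in at most $\lambda$ of their supports. Then $\sum_{Q\in\mathcal F}a_Q(x)\le2\lambda\|x\|$.*

*Proof.* Add up the maximizing functions. For any two points, at most $2\lambda$ summands are nonzero at one of them. So the sum is $2\lambda$-Lipschitz. $\square$

In particular, with $\Lambda=6\cdot2^k(L+1)$,
$$\sum_Qa_Q(x)\le\Lambda\qquad\text{whenever }\|x\|\le3. \tag{7}$$

**Definition 12 (Salient cells).** Fix a threshold $\theta_Q>0$ for each cell. The cell $Q$ is *salient* for $x$ if $a_Q(x)>\theta_Q$. Its *excess* is $u_Q(x)=\max\{0,a_Q(x)-\theta_Q\}$.

The thresholds also determine a set of simple vectors, as follows. A cell $Q'$ of level $\ell'$ is a *neighbor* of a cell $Q$ of level $\ell$ if $\ell'\le\ell+1$ and $\mathrm{dist}(U_{Q'},U_Q)\le2^{\ell+4}$. Let $\theta^*_Q$ be the sum of the thresholds of all neighbors of $Q$. A fixed cell is a neighbor of $O(1)$ cells of each level, so
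$$\sum_Q\theta_Q^*=O(L)\sum_Q\theta_Q. \tag{8}$$
Set
$$\eta=\frac1{256(k+2)},\qquad \rho_Q=\frac{2(k+1)\Lambda}{\eta}\,\theta^*_Q,\qquad \mathcal B=\Big\{\sum_Qf_Q\omega_Q\ :\ |f_Q|\le\rho_Q\text{ for all }Q\Big\}.$$

The next lemma is our counterpart of the fact that a near curve visits the vertices of a signature. It says that a vector far from $\mathcal B$ shares salient cells with each of its near neighbors. The essential point is that the bound on $\|x-x'\|$ does not depend on the number of levels.

**Lemma 13.** *Let $x,x'\in V$ satisfy $\|x\|\le3$, $\mathrm{dist}(x,\mathcal B)\ge1/64$ and $\|x-x'\|\le\eta/(5\cdot2^k)$. Then*
$$\sum_Q\min\{u_Q(x),u_Q(x')\}\ge\eta .$$

*Proof.* We snap $x$ to a grid whose resolution varies with the location. We show that the result lies in $\mathcal B$, and we charge the error to a family of cells with bounded overlap.

*The resolution.* Call a cell $Q$ of level less than $L$ *heavy* if $a_Q(x)>\Lambda\theta_Q^*/\eta$. By (7),
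$$\sum_{Q\text{ heavy}}\theta^*_Q\le\eta. \tag{9}$$
Let $s(z)$ be the maximum of $0$ and the numbers $2^{\ell+1}-\mathrm{dist}(z,U_Q)/8$, taken over all heavy cells $Q=(\ell,v)$. The function $s$ is $\frac18$-Lipschitz.

For $0\le\ell<L$, let $\zeta_\ell(z)$ be $2-s(z)/2^\ell$ truncated to $[0,1]$. Put $\zeta_{-1}=0$ and $\zeta_L=1$. These functions are nondecreasing in $\ell$. So the differences $\chi_\ell=\zeta_\ell-\zeta_{\ell-1}$, for $0\le\ell\le L$, take values in $[0,1]$ and sum to $1$. Both $\zeta_\ell$ and $\chi_\ell$ are $2^{-\ell}$-Lipschitz. Define
$$\hat x=\sum_{\ell=0}^LS_\ell(\chi_\ell x)=\sum_{\ell=0}^{L-1}(S_\ell-S_{\ell+1})(\zeta_\ell x).$$
The second equality is summation by parts, together with $S_Lx=0$.

*The vector $\hat x$ lies in $\mathcal B$.* By (6), we can write $\hat x=\sum_Qf_Q\omega_Q$ with $f_Q=2^{\ell+1}(\psi_Q\zeta_\ell)\cdot x$ for each cell $Q$ of level $\ell<L$. If $Q$ is heavy, then $s\ge2^{\ell+1}$ on $U_Q$. So $\zeta_\ell$ vanishes there and $f_Q=0$. Otherwise we use that $\psi_Q\zeta_\ell$ is $(k+1)2^{-\ell}$-Lipschitz and vanishes outside $U_Q$. This gives $|f_Q|\le2(k+1)a_Q(x)\le\rho_Q$.

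*The error.* Call $Q=(\ell,v)$ *active* if $\ell\ge1$ and $\chi_\ell$ is nonzero somewhere on $U_Q$. Let $\phi$ be $1$-Lipschitz. Since $S_0=I$ and the tents of each level sum to $1$,
$$\phi\cdot(x-\hat x)=\sum_{\ell=1}^L\phi\cdot(I-S_\ell)(\chi_\ell x)=\sum_{Q=(\ell,v)\text{ active}}\big((\phi-\phi(v))\psi_Q\chi_\ell\big)\cdot x .$$
The function $\psi_Q\chi_\ell$ takes values in $[0,1]$, is $(k+1)2^{-\ell}$-Lipschitz, and vanishes outside $U_Q$. On $U_Q$ we have $|\phi-\phi(v)|\le2^\ell$. So each product in the last sum is $(k+2)$-Lipschitz and vanishes outside $U_Q$. Therefore
$$\frac1{64}\le\|x-\hat x\|\le(k+2)\sum_{Q\text{ active}}a_Q(x),$$
and hence
$$\sum_{Q\text{ active}}a_Q(x)\ge4\eta. \tag{10}$$

*Active cells have small thresholds.* Let $Q'$ be active of level $\ell'$, and let $z\in U_{Q'}$ satisfy $\chi_{\ell'}(z)\ne0$. Then $\zeta_{\ell'-1}(z)<1$, so $s(z)>2^{\ell'-1}$. Let $Q=(\ell,v)$ be a heavy cell that attains $s(z)$. It satisfies $\ell'\le\ell+1$ and $\mathrm{dist}(z,U_Q)\le2^{\ell+4}$. Thus every active cell is a neighbor of a heavy cell, and (9) yields
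$$\sum_{Q\text{ active}}\theta_Q\le\eta. \tag{11}$$

*Active cells have bounded overlap.* Keep $Q'$ and $z$ as above, and suppose that $\ell'<L$. Then also $\zeta_{\ell'}(z)>0$, so $s(z)<2^{\ell'+1}$. On $U_{Q'}$ the function $s$ varies by less than $2^{\ell'-2}$. Hence $2^{\ell'-2}<s<2^{\ell'+2}$ throughout $U_{Q'}$.

It follows that a given point lies in supports of active cells of at most four levels below $L$. Including level $L$, it lies in at most $5\cdot2^k$ such supports. By Lemma 11,
$$\sum_{Q\text{ active}}a_Q(x-x')\le2\eta. \tag{12}$$

Finally, $\min\{u_Q(x),u_Q(x')\}\ge a_Q(x)-\theta_Q-a_Q(x-x')$. Summing this over the active cells and applying (10), (11) and (12) proves the lemma. $\square$

### 3.2 The data structure

**The data structure.** We use the trees of Section 2.2, so we only have to describe a splitter for a spread set $P$. We represent a multiset $A$ by $(\mathbf 1_A-\mathbf 1_o)/R\in V$, with $R$ measured in grid units. Then $P$ is spread around $0$. Set
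$$M=(32\Lambda/\eta)^{1/\epsilon},\qquad\theta_Q=\frac1N+\frac M{|P|}\sum_{x\in P,\ \|x\|\le3}a_Q(x).$$
By Markov's inequality, each cell is salient for at most $|P|/M$ of the points $x\in P$ with $\|x\|\le3$.

Call $x\in P$ *irregular* if $\|x\|\le2$ and $\mathrm{dist}(x,\mathcal B)>1/32$. We distinguish two cases.

*Case A: at least $|P|/8$ points are irregular.* Define the $1$-Lipschitz function
$$G(x)=\min\{\mathrm{dist}(x,\mathcal B),\,3-\|x\|\}.$$
Draw $t$ uniformly from $[1/64,1/32]$. For each $i\in[N]$, independently draw a uniform cell $Q_i$ and a uniform number $t_i\in[0,\Lambda]$. We say that $i$ *hits* $x$ if $t_i<u_{Q_i}(x)$. If $G(x)\le t$, the label of $x$ is $\bot$. Otherwise its label is the first index that hits it, or $0$ if there is none.

*Case B: fewer than $|P|/8$ points are irregular.* Let $W=\sum_Q\rho_Q$, and define
$$|z|^2=W\cdot\min\Big\{\sum_Qf_Q^2/\rho_Q\ :\ z=\sum_Qf_Q\omega_Q\Big\}.$$
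This is a quotient of a weighted $\ell_2$ norm, so it comes from an inner product on $V$. We use the splitter of Lemma 10 for this inner product, with $D=W$ and
$$P_0=\{x\in P:\|x\|\le2,\ \mathrm{dist}(x,\mathcal B)\le1/32\}.$$

**The query algorithm.** The procedure is the one in Section 2.2. The values $\|x\|$, $a_Q(x)$ and $\mathrm{dist}(x,\mathcal B)$ are optima of linear programs of size $\mathrm{poly}(N)$.

### 3.3 Analysis

**Lemma 14.** *For a suitable $\delta=\Theta(\epsilon^3/\log L)$, the construction gives a $(\delta,\Omega(\epsilon^2/\log L))$-splitter. It meets the requirements of Lemma 9 with $T=\mathrm{poly}(N)$.*

*Proof.* Consider Case A. Irregular points never receive the label $\bot$, so this class contains at most $7|P|/8$ points of $P$. A point with label $i\ge1$ has norm at most $3$, and $Q_i$ is salient for it. So such a class contains at most $|P|/M$ points of $P$.

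Let $p\in P$ and $\|p-q\|\le\delta$. With probability at least $1-64\delta$, the values $G(p)$ and $G(q)$ lie on the same side of $t$. Condition on such a value of $t$.

If both values are at most $t$, both labels are $\bot$. The random variable in Definition 7 is then at least $(8/7)^\epsilon\ge1+\epsilon/8$.

If both values exceed $t$, then $\|p\|,\|q\|\le3$ and $\mathrm{dist}(p,\mathcal B)\ge1/64$. By (7), a given index hits at least one of $p,q$ with probability at most $2/N$. By Lemma 13, it hits both with probability at least $\eta/(N\Lambda)$. So $p$ and $q$ receive the same label $i\ge1$ with probability at least
$$\sum_{i=1}^N\Big(1-\frac2N\Big)^{i-1}\frac{\eta}{N\Lambda}\ge\frac\eta{16\Lambda}.$$
The conditional expectation in Definition 7 is therefore at least $M^\epsilon\eta/(16\Lambda)=2$.

Altogether, the expectation is at least $(1-64\delta)(1+\epsilon/8)\ge1+\epsilon/16$, provided that $\delta\le\min\{\epsilon/2048,\ \eta/(5\cdot2^k)\}$.

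Now consider Case B. Since $P$ is spread, $|P_0|\ge5|P|/8$. For any representation $z=\sum_Qf_Q\omega_Q$, the Cauchy–Schwarz inequality gives
$$\|z\|\le\sum_Q|f_Q|\le\Big(W\sum_Qf_Q^2/\rho_Q\Big)^{1/2}.$$
Thus $\|z\|\le|z|$. Every $\hat x\in\mathcal B$ satisfies $|\hat x|^2\le W\sum_Q\rho_Q=W^2$, and $W\ge2$. So the hypotheses of Lemma 10 hold with $D=W$.

By (7), we have $\sum_Q\theta_Q\le1+M\Lambda$. Then (8) gives $W=O(ML^3)$, and hence
$$\log D=O(\epsilon^{-1}\log L).$$
This yields the stated values of $\delta$ and $\beta$.

Finally, (6) represents any $z\in V$ with coefficients $|f_Q|\le2k\|z\|$. Since $\rho_Q\ge1/N$, we may take $\Gamma=2kN\sqrt W$. The inner product is obtained by inverting $W^{-1}\sum_Q\rho_Q\omega_Q\omega_Q^{\mathsf T}$ on $V$. Hence $T=\mathrm{poly}(N)$. $\square$

Lemmas 9 and 14 give the factor $c=O(\epsilon^{-3}\log L)$ on the grid, for any query radius. To pass to arbitrary point sets we use one more shifted grid, in the manner of [12].

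**Theorem 4 (restated).** *For multisets of $m$ points in $\mathbb R^k$ under the earth mover's distance, the $O(\epsilon^{-3}\log\log m)$-ANN problem can be solved with space $n^{1+\epsilon}\mathrm{poly}(m)$, query time $n^{\epsilon}\mathrm{poly}(m)$ and preprocessing time $n^{2+\epsilon}\mathrm{poly}(m)$.*

*Proof.* Let $r=1$. Round all coordinates down to multiples of $1/m$. This moves each multiset by at most $1$. After multiplying by $m$, all points are integral, and a near pair has distance at most $3m$.

Partition $\mathbb Z^k$ into cubes of side $w=6km$, with a uniformly random integer shift. The *key* of a multiset is the multiset of cubes that contain its points. Fix an optimal matching of a near pair. The probability that some matched pair of points is separated is at most $k\cdot3m/w=1/2$. If none is separated, the two keys agree.

We treat the inputs of each key separately. Order the occupied cubes lexicographically, and translate the $i$-th cube so that its lowest corner is $(2wi,0,\dots,0)$. The translated multisets lie in a grid with $\Delta=O(m^2)$. Points in the same cube are at distance less than $w$, and points in different cubes are at distance more than $w$.

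Two multisets with the same key have equally many points in each cube. After translation, an optimal matching therefore stays within the cubes, since any crossing pairs could be rematched more cheaply inside them. Hence the translation never decreases a distance between multisets with the same key. It also keeps the near pair within distance $3m$ if no matched pair was separated.

For each key we build the grid data structure with radius $3m$ and parameter $\epsilon/3$. Here $L=O(\log m)$ and $N=\mathrm{poly}(m)$. A query is rounded, translated and passed to the structure for its key. Any reported multiset has original distance at most $3c+2$ from the query. If a near neighbor exists, a multiset is reported with probability at least $\frac12\cdot\frac23$. Three independent copies raise this probability above $2/3$. $\square$

## 4 Conclusions

Hashing signatures gives an efficient $O(\log d)$-ANN data structure for every norm. Combined with salient cells, it gives the factor $O(\log\log m)$ for the earth mover's distance in fixed dimension. In the plane this is below the distortion of every embedding into $\ell_1$. We have not shown that either factor is optimal, and two questions seem natural.

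1. Does the planar earth mover's distance admit a constant factor with polynomial space and sublinear query time? Our remaining loss is the logarithm of the number of grid levels.
2. Can every norm be handled with the factor $O(\log\log d)$ that is known for $\ell_\infty$ [14]?

## References

1. A. Andoni, K. Do Ba, P. Indyk, D. Woodruff. Efficient sketches for earth-mover distance, with applications. FOCS 2009.
2. A. Andoni, P. Indyk, R. Krauthgamer. Overcoming the $\ell_1$ non-embeddability barrier: algorithms for product metrics. SODA 2009.
3. A. Andoni, R. Krauthgamer, I. Razenshteyn. Sketching and embedding are equivalent for norms. STOC 2015.
4. A. Andoni, A. Naor, A. Nikolov, I. Razenshteyn, E. Waingarten. Data-dependent hashing via nonlinear spectral gaps. STOC 2018.
5. A. Andoni, A. Naor, A. Nikolov, I. Razenshteyn, E. Waingarten. Hölder homeomorphisms and approximate nearest neighbors. FOCS 2018.
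6. A. Andoni, H. L. Nguyen, A. Nikolov, I. Razenshteyn, E. Waingarten. Approximate near neighbors for general symmetric norms. STOC 2017.
7. A. Andoni, I. Razenshteyn. Optimal data-dependent hashing for approximate near neighbors. STOC 2015.
8. K. Bringmann, A. Driemel, A. Nusser, I. Psarros. Tight bounds for approximate near neighbor searching for time series under the Fréchet distance. SODA 2022.
9. M. Charikar. Similarity estimation techniques from rounding algorithms. STOC 2002.
10. M. Datar, N. Immorlica, P. Indyk, V. Mirrokni. Locality-sensitive hashing scheme based on $p$-stable distributions. SoCG 2004.
11. A. Driemel, A. Krivošija, C. Sohler. Clustering time series under the Fréchet distance. SODA 2016.
12. A. Driemel, I. Psarros. ANN for time series under the Fréchet distance. arXiv:2008.09406.
13. M. Grötschel, L. Lovász, A. Schrijver. *Geometric Algorithms and Combinatorial Optimization*. Springer, 1988.
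14. P. Indyk. On approximate nearest neighbors under $\ell_\infty$ norm. J. Comput. Syst. Sci. 63, 2001.
15. P. Indyk, N. Thaper. Fast image retrieval via embeddings. Workshop on Statistical and Computational Theories of Vision, 2003.
16. R. Jayaram, E. Waingarten, T. Zhang. Data-dependent LSH for the earth mover's distance. STOC 2024.
17. J. Kleinberg, É. Tardos. Approximation algorithms for classification problems with pairwise relationships. J. ACM 49, 2002.
18. D. Kush, A. Nikolov, H. Tang. Near neighbor search via efficient average distortion embeddings. SoCG 2021.
19. J.-J. Moreau. Proximité et dualité dans un espace hilbertien. Bull. Soc. Math. France 93, 1965.
20. A. Naor. An average John theorem. Geom. Topol. 25, 2021.
21. A. Naor, G. Schechtman. Planar earthmover is not in $L_1$. SIAM J. Comput. 37, 2007.
22. E. M. Stein. *Singular Integrals and Differentiability Properties of Functions*. Princeton University Press, 1970.

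## A Computational model

Our real RAM supports floors and square roots, and it can draw uniform and Gaussian random numbers. Dictionaries are balanced search trees. We may decrease $\epsilon$ by at most a factor $2$ so that $1/\epsilon$ is an integer. The linear programs of Section 3 then have rational data of polynomial length and are solved exactly.

The convex programs of Lemma 10 are solved approximately. We use the following form of the ellipsoid method [13, Chapter 4]. Suppose that a convex Lipschitz function on a Euclidean ball can be evaluated to any requested precision. Then it can be minimized deterministically up to a given additive error. The time is polynomial in the dimension and in the logarithms of the radius, the Lipschitz constant and the inverse error.

**Bounded domains.** A signature satisfies $|\sigma_\tau(z)|^2\le2\tau\|z\|$, as one sees by comparing with $y=0$. Since $F(\tau)\le2$, Lemma 6(i) shows that an optimal center satisfies $\|b\|\le4+\tau/2$. Hence $|b|\le\Gamma(4+\tau/2)$.

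To avoid evaluating signatures of very distant points, we draw $t$ uniformly from $[2,3]$ and give all points with $\|z\|>t$ one extra label. This does not affect $P_0$. It adds at most $\delta$ to the probability of separating a near pair. Since $1/32\le\tau=O(D^2)$, all radii and Lipschitz constants are now polynomial in $\Gamma D$.

**Precision.** We evaluate $K_\tau$ and $K_{\tau/2}$ up to an additive error $\delta/2$. The objective in Definition 5 is $(1/\tau)$-strongly convex. So we obtain deterministic functions $\tilde H$ and $\tilde g$ with $|\tilde H-H|\le\delta$ and $|\tilde g-g|\le\sqrt\delta$, and these are the functions that we hash. Since $\delta=O(\kappa\epsilon^2\xi)$, the following statements hold for small $\kappa$.

- The numbers $\mu_j$ and $\mathbb E|H(x)-H(x')|$ are known up to an error $2\delta$; the latter is computed by sorting. This suffices to select an index with $\mu_j\ge2\xi$, and a case that applies.
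- In Case 1, two uniform points of $P_0$ are still separated with probability at least $(\mu/32-2\delta)/8=\Omega(\xi)$.
- In Case 2, a pair with $|g(x)-g(x')|\ge\sqrt\xi$ still satisfies $|\tilde g(x)-\tilde g(x')|\ge w$.
- For a near pair, the values of $\tilde H$ differ by at most $4\delta$, and those of $\tilde g$ by at most $4\sqrt\delta$.

Thus only the constants in the proof of Lemma 10 change. A splitter is described by the inner product, $O(1)$ vectors and $O(1)$ numbers. It is evaluated in time $T=\mathrm{poly}(\dim V,\log(\Gamma D/\delta))$, counting each oracle call as one step. It is sampled in time $|P|T$, apart from the sorting, whose logarithmic factor is covered by Lemma 9.
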